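\documentclass{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Rm}{\mathbb{R}}
\newcommand{\mC}{\mathcal{C}}
\newcommand{\mS}{\mathcal{S}}
\newcommand{\mJ}{\mathcal{J}}
\newcommand{\mI}{\mathcal{I}}
\newcommand{\Lie}{\mathcal{L}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}[lem]{Corollary}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{defn}[lem]{Definition}

\numberwithin{equation}{section}

\begin{document}

\title{Vacuum extensions of globally hyperbolic spacetimes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a globally hyperbolic solution of the vacuum Einstein equations which extends as a smooth Lorentzian manifold also extends as a smooth solution. A maximal development then has a continuum of such extensions, which differ arbitrarily close to the horizon. Existence can fail for spacetimes which only have a temporal function. This answers a question of Geroch.
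\end{abstract}

\maketitle

\section{Introduction}

We fix a dimension $n\geq 4$ and a real number $\Lambda$. Manifolds are Hausdorff and have no boundary, and all metrics, functions and tensors are $C^\infty$. A {\it spacetime} is a connected time oriented Lorentzian manifold $(M,g)$ of dimension $n$.

For causality we use the language of Bernard and Suhr \cite{BS1,BS2}. The future causal vectors form a closed cone field $\mC_g$. We write $\mJ^\pm$ for the causal future and past, and $\mI^\pm$ for the chronological ones. A function $\tau$ is {\it temporal} if $d\tau>0$ on $\mC_g$. It is {\it completely uniform} if $d\tau\cdot v\geq |v|$ on $\mC_g$ for some complete Riemannian metric. Over a compact set, every temporal function satisfies this inequality up to a constant factor, so that its variation controls the length of causal curves. The spacetime is {\it globally hyperbolic} if it has no closed causal curve and if $\mJ^+(K)\cap\mJ^-(K')$ is compact whenever $K$ and $K'$ are. By \cite{BS1,BS2}, this is equivalent to the existence of a completely uniform temporal function.

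A {\it past set} is an open set $P$ such that $\mJ^-(P)\subset P$. Then $\mI^-(\bar P)\subset P$, and the complements of $P$ and of $\bar P$ are invariant under $\mJ^+$. The set $P$ remains a past set if the metric is modified outside of $P$, as one sees by stopping a past directed causal curve when it first reaches $\partial P$.

The metric $g$ is {\it vacuum} if the tensor
$$G(g):=\Ric(g)-\tfrac12\Scal(g)\,g+\Lambda g$$
vanishes. An {\it extension} of $M$ is a connected Lorentzian $n$-manifold $N$ which contains $M$ isometrically as a proper open subset. Neither an equation nor a causality condition is imposed on $N$. If the metric of $N$ is vacuum, we speak of a {\it vacuum extension}. An {\it exit} is a timelike geodesic $\gamma:[0,1]\to N$ such that $\gamma([0,1[)\subset M$ and $\gamma(1)\notin M$.

\begin{lem}\label{lem-exit}
Every extension contains an exit.
\end{lem}

\begin{proof}
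In a convex normal neighborhood of a point $x\in\partial M$, choose $y\in\mI^-(x)$. If $y\in M$, follow the geodesic from $y$ to $x$ until it leaves $M$. Otherwise, the neighborhood $\mI^+(y)$ of $x$ contains a point $z\in M$, and we follow the geodesic from $z$ to $y$.
\end{proof}

A {\it maximal development} is a vacuum spacetime with a spacelike Cauchy hypersurface $\Sigma$, which has no vacuum extension in which $\Sigma$ is still a Cauchy hypersurface. By the theorem of Choquet-Bruhat and Geroch \cite{CBG}, each connected solution of the constraint equations has exactly one maximal development.

Our main tool is a second cone field, strictly narrower than $\mC_g$. Let $\tau$ be a temporal function, $\nu$ the future unit normal of its levels, and $h$ the restriction of $g$ to $\ker d\tau$.

\begin{defn}\label{def-E}
The constraint part $w(g)=(\rho,j)$ and the evolution part $E(g)$ of $G(g)$ are
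$$
\rho=G(g)(\nu,\nu),\qquad j=-G(g)(\nu,\cdot)|_{\ker d\tau},\qquad
E(g)=G(g)|_{\ker d\tau}-\tfrac14\rho\, h .
$$
The slow cone field is $\mS_g=\{s\nu+X:\ s>0,\ X\in\ker d\tau,\ |X|_h\leq s/2\}$.
\end{defn}

Note that $\mS_g$ is the cone field of the Lorentzian metric $g+\frac34\nu^\flat\otimes\nu^\flat$, and that its vectors are timelike for $g$. For arbitrary $w=(\rho,j)$ and $e$, we set
$$
T_g(w,e)=\rho\,\nu^\flat\otimes\nu^\flat+\nu^\flat\otimes j+j\otimes\nu^\flat+\tfrac14\rho\,h+e,
$$
where $j$, $h$ and $e$ are extended so as to annihilate $\nu$. Thus $G(g)=T_g(w(g),E(g))$.

We say that a linear system $A^\mu\partial_\mu u+Bu=0$ with symmetric matrices $A^\mu$ {\it propagates within} a Lorentzian cone field $\mC$ if $A^\mu\xi_\mu$ is positive definite for each covector $\xi$ which is positive on $\mC$. By the classical energy estimate, a solution which vanishes on an open piece of an acausal spacelike hypersurface then vanishes on its domain of dependence for $\mC$, see \cite{CB,Ri}. The factor $1/4$ was chosen with the following lemma in mind.

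\begin{lem}\label{lem-slow}
Assume that $g$ is vacuum on a past set $P$, and that $E(g)=0$ near a point $p\in\bar P$. Then $g$ is vacuum near $p$.
\end{lem}

\begin{proof}
Near $p$, the Bianchi identity reads $\dv T_g(w,0)=0$, with $w=w(g)$. This is a homogeneous linear system for $w$, with principal part
\begin{equation}\label{eq-sound}
\tfrac14\big(\nu\cdot\rho+\dv_h j\big),\qquad \nabla_\nu j+\tfrac14\, d\rho|_{\ker d\tau}.
\end{equation}
It is symmetric, and its symbol at $\xi$ is the quadratic form
$$
\tfrac14\xi(\nu)\rho^2+\tfrac12\rho\,\xi(j^\sharp)+\xi(\nu)|j|^2 .
$$
This form is positive definite when $\xi(\nu)>\frac12\big|\xi|_{\ker d\tau}\big|$, so the system propagates within $\mS_g$.

For small $\eta>0$, the $\mS_g$-past of $p$ meets the level $\{\tau=\tau(p)-\eta\}$ in a compact subset of $\mI^-(p)\subset P$. A neighborhood of $p$ is therefore contained in the $\mS_g$-domain of dependence of a small open piece of this level on which $w=0$. We conclude that $w=0$, hence $G(g)=0$, near $p$.
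\end{proof}

It is known that the speed of the constraints depends on the way the evolution equations are written. This was studied by Frittelli \cite{Fr}, and Kov\'acs and Reall \cite{KR} give a separate cone to the constraints in order to obtain well posed formulations of modified theories of gravity. We use this freedom for a different purpose, which is to push the vacuum region beyond the domain of dependence.

We address two questions on what happens where global hyperbolicity ends. The first goes back to Geroch \cite{Ge}, see also \cite{Ma}: does a vacuum spacetime which has an extension have a vacuum extension? To our knowledge it has remained open, even for maximal developments. The second is whether an extension of a maximal development always signals a failure of determinism. Both concern the meaning of the strong cosmic censorship conjecture \cite{Ch1,Ri}. This conjecture is usually stated as the generic absence of extensions of any kind, whereas its purpose is the uniqueness of solutions. We begin with an existence result.

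\begin{thm}\label{thm-past}
Let $(N,g_0)$ be a spacetime with a temporal function $\tau$, and let $P$ be a past set on which $g_0$ is vacuum. There exists a Lorentzian metric $g$ on $N$, for which $\tau$ is temporal, which is equal to $g_0$ on $P$ and vacuum on a neighborhood of $\bar P$.
\end{thm}

The proof occupies Sections \ref{sec-evol} and \ref{sec-past}. The closest earlier results we know of rely on the characteristic Cauchy problem \cite{Re,Ch2}. In particular, Chru\'sciel and Cong \cite{CC} extend vacuum data across a smooth boundary. Such methods integrate the constraints along the generators of smooth null hypersurfaces. In Theorem \ref{thm-past} the boundary of $P$ is only Lipschitz, it need not be compact, and its causal type may vary. This generality is needed, because Cauchy horizons can fail to be differentiable on a dense set \cite{CG}.

\begin{cor}
Let $N$ be a spacetime with a temporal function, and let $\Sigma$ be an acausal spacelike hypersurface which is closed as a subset. If the metric is vacuum on the domain of dependence $D(\Sigma)$, then its restriction to $D(\Sigma)$ extends to a vacuum metric on a neighborhood of the whole Cauchy horizon of $\Sigma$.
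\end{cor}

\begin{proof}
The open sets $N^\pm=D(\Sigma)\cup\mI^\pm(\Sigma)$ cover the closure of $D(\Sigma)$ and meet along $D(\Sigma)$, see \cite[Chapter 14]{ON}. Moreover $D(\Sigma)$ is a past set of $N^+$, and a past set of $N^-$ for the reversed time orientation. We apply Theorem \ref{thm-past} in each of them.
\end{proof}

An arbitrary extension need not have a temporal function, nor contain $M$ as a past set. In Section \ref{sec-gh} we use global hyperbolicity to recover this situation near an exit, and obtain our main result.

\begin{thm}\label{thm-gh}
A globally hyperbolic vacuum spacetime which has an extension has a vacuum extension. More precisely, each exit of an extension is also an exit of some vacuum extension.
\end{thm}

The second question has a positive answer, in a local form which is proved in Section \ref{sec-many}.

\begin{thm}\label{thm-many}
Let $M$ be a maximal development, and let $\gamma$ be an exit of some extension of $M$. There exists a family of $2^{\aleph_0}$ vacuum extensions, each having $\gamma$ as an exit, with the following property: for two distinct members of the family, no isometry between neighborhoods of $M\cup\{\gamma(1)\}$ restricts to the identity of $M$.
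\end{thm}

Inequivalent vacuum extensions were known for special solutions, such as the Taub and Gowdy spacetimes treated by Chru\'sciel and Isenberg \cite{CI}; see also \cite{IK} for local examples at the Kerr horizon. Those of Theorem \ref{thm-many} exist without any symmetry, and they differ by their local geometry.

\begin{cor}
For a maximal development $M$, the following are equivalent:
\begin{enumerate}
\item $M$ has no extension.
\item $M$ has no vacuum extension.
\item Any two vacuum spacetimes containing $M$ embed isometrically into a third one, by maps which agree on $M$.
\end{enumerate}
\end{cor}

\begin{proof}
It is clear that (1) implies (2) and that (2) implies (3). If (1) fails, then so does (3), by Lemma \ref{lem-exit} and Theorem \ref{thm-many}.
\end{proof}

The three corresponding forms of strong cosmic censorship are thus equivalent in the smooth category, for every class of initial data and every notion of genericity. We prove nothing about the validity of the conjecture, or about its versions for extensions of low regularity.

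Finally, global hyperbolicity cannot be dropped from Theorem \ref{thm-gh}, so that the unrestricted form of Geroch's question has a negative answer.

\begin{thm}\label{thm-ex}
For $n=4$ and $\Lambda=0$, there exists a static vacuum spacetime with a temporal function, which has an extension but no vacuum extension.
\end{thm}

This example is described in Section \ref{sec-ex}.

\section{The evolution equation on compact sets}\label{sec-evol}

Throughout this section, $(N,g)$ is a spacetime, not necessarily vacuum, with a temporal function $\tau$. By a metric we mean a Lorentzian metric for which $\tau$ is temporal. Causal futures are those of $g$. Convergence and smallness refer to the $C^\infty$ topology on compact sets. We call {\it source} a field of symmetric bilinear forms on $\ker d\tau$.

\begin{prop}\label{prop-solve}
Let $P$ be a past set and $K$ a compact set. Let $f_k$ be a sequence of sources which vanish on $P$ and converge to $0$. For large $k$, there exist metrics $g_k$ on $N$, equal to $g$ on $P$ and outside of a fixed compact set, such that $g_k\to g$ and
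$$E(g_k)=E(g)+f_k\quad\text{on }K.$$
\end{prop}

Since $N$ is not assumed globally hyperbolic, we solve the equation in thin slabs and truncate the solution after each of them. We use the wave gauge relative to $g$, see \cite{CB}. Let $D$ be the connection of $g$. To a metric $g'$ we associate the vector field and the tensor
$$
V(g')^\lambda=g'^{\mu\sigma}(\Gamma'-\Gamma)^\lambda_{\mu\sigma},\qquad
\hat G(g')=G(g')-\tfrac12\big(\Lie_Vg'-(\dv_{g'}V)\,g'\big).
$$
The {\it Cauchy data} of $g'$ on a level of $\tau$ are its $1$-jet along this level. They determine $V(g')$ there, and also $w(g')$, by the Gauss and Codazzi equations.

\begin{lem}\label{lem-slab}
For each compact set $K$ there exists $\eta>0$ such that, in each slab $N_t=\tau^{-1}([t,t+\eta])$, the causal future of $K\cap N_t$ is compact and the following holds.

Consider a source $f$, and Cauchy data on $\{\tau=t\}$ which satisfy $V=0$. Assume that $f$ and the difference between these data and those of $g$ are supported in $K$ and small enough. Then there exists a metric $g'$ on $N_t$ with these Cauchy data such that
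$$V(g')=0,\qquad E(g')=E(g)+f .$$
It is equal to $g$ outside of the causal future in $N_t$ of the two supports. It depends continuously on $f$ and on the data, and smoothly on parameters.
\end{lem}

\begin{proof}
We endow $N$ with a complete Riemannian distance $d$. If $\eta$ is small, each causal curve which meets $\{d(\cdot,K)\leq1\}$, and along which $\tau$ varies by at most $\eta$, has length less than $1/4$. By the limit curve lemma, the causal future $Z$ of $K\cap N_t$ in $N_t$ is compact. The gradient lines of $\tau$ issued from $S=\{\tau=t,\ d(\cdot,K)<1\}$ identify a neighborhood of $Z$ in $N_t$ with $[t,t+\eta]\times S$.

We set $e=E(g)+f$ and consider the system
\begin{equation}\label{eq-red}
\hat G(g')=T_{g'}(w',e),\qquad \dv_{g'}T_{g'}(w',e)=0,
\end{equation}
in which $g'$ and $w'$ are independent unknowns. As initial value of $w'$ we take the value of $w$ determined by the Cauchy data.

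After reversing the trace, the first equation takes the form
$$g'^{\mu\sigma}D_\mu D_\sigma g'=F(x,g',Dg',w',e).$$
The second one has the principal part \eqref{eq-sound}, computed with $g'$, and its other terms are functions of $(x,g',Dg',w',e,De)$. With $Dg'$ as an additional unknown, \eqref{eq-red} is therefore a quasilinear symmetric hyperbolic system. For $f=0$, it has the solution $(g,w(g))$.

Away from the support of $f$, the difference between any solution and $(g,w(g))$ satisfies a homogeneous linear system whose principal coefficients are evaluated at $g$. This system propagates within $\mC_g$. We may thus modify the coefficients of the equation for the difference away from $Z$, and replace $S$ by a closed manifold: the difference stays in the causal future of the two supports, which is contained in $Z$. The theory of existence and Cauchy stability for symmetric hyperbolic systems, see \cite[Chapter 16]{Ta} and \cite{Ri}, now provides a solution on the whole slab for small perturbations, with the stated dependence.

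It remains to check that $V=V(g')$ vanishes. By \eqref{eq-red}, the tensor
$$Q:=\Lie_Vg'-(\dv_{g'}V)\,g'=2\big(G(g')-T_{g'}(w',e)\big)$$
is divergence free, which means that $\Box_{g'}V+\Ric(g')\cdot V=0$. On the initial level we have $V=0$, which gives $Q(\nu',\cdot)=(\nabla'_{\nu'}V)^\flat$, and this is zero by the choice of $w'$. So $V$, which is supported in $Z$, vanishes identically. We conclude that $G(g')=T_{g'}(w',e)$, that is, $w(g')=w'$ and $E(g')=e$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-solve}]
Let $W$ be a relatively compact open neighborhood of $K$, and let $\zeta$ be a function equal to $1$ on $W$, with compact support $K'$. We take the number $\eta$ associated to $K'$ by Lemma \ref{lem-slab}, and set $t_i=t_0+i\eta$, with $t_0<\min_{K'}\tau$. Finitely many slabs $N_{t_i}$ cover $K'$. We apply the lemma in each of them in turn, with the source $\zeta f_k$. In the first one, we use the Cauchy data of $g$.

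Suppose that metrics $g'_k$ have been obtained on $N_{t_{i-1}}$ for large $k$, that they are equal to $g$ on $P$, and that they converge to $g$. On $\{\tau=t_i\}$, we take the Cauchy data of
$$
g+\zeta\,(g'_k-g)+(\tau-t_i)(d\tau\otimes\alpha_k+\alpha_k\otimes d\tau).
$$
On this level, the last term leaves the metric unchanged and adds $|d\tau|^2\alpha_k$ to $V^\flat$. There is thus a unique one-form $\alpha_k$ along the level for which $V=0$. It vanishes on $W$, on $P$ and outside of $K'$, and it converges to $0$. The lemma applies for large $k$. The resulting metrics on $N_{t_i}$ converge to $g$, and they are equal to $g$ on $P$ because the complement of $P$ is invariant under $\mJ^+$.

On $W\cap\{\tau=t_i\}$, the solutions of \eqref{eq-red} in the two adjacent slabs have the same initial values. Since the level is not characteristic, they agree there to infinite order. Together they define a smooth metric $g'_k$ on $W$, which satisfies $E(g'_k)=E(g)+f_k$. We set $g_k=g+\zeta'(g'_k-g)$, where $\zeta'$ is compactly supported in $W$ and equal to $1$ near $K$.
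\end{proof}

\section{Crossing the boundary of a past set}\label{sec-past}

Theorem \ref{thm-past} is obtained by a Mittag-Leffler argument. It rests on the fact, also used in \cite{Re,Ch2}, that the error to be corrected vanishes to infinite order.

\begin{lem}\label{lem-flat}
Let $e$ be a tensor field which vanishes on an open set $P$, and let $K\subset\bar P$ be compact. There exist functions $\chi_k$, each equal to $1$ near $K$, such that $\chi_ke\to0$ in the $C^\infty$ topology.
\end{lem}

\begin{proof}
By mollification, we find $\chi_k$ supported within distance $1/k$ of $K$, with derivatives of order $m$ bounded by $C_mk^m$. All the derivatives of $e$ vanish on $K$, so each of them is $O(k^{-l})$ on the support of $\chi_k$, for every $l$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-past}]
Let $K_i$, $i\geq0$, be an exhaustion of $N$ by compact sets, each contained in the interior of the next. Let $\epsilon$ be a positive continuous function such that every symmetric tensor $g$ with $|g-g_0|\leq\epsilon$ is a Lorentzian metric for which $\tau$ is temporal.

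We construct metrics $g_i$ equal to $g_0$ on $P$. Given $g_i$, the set $P$ is a past set for $g_i$, and $E(g_i)$ vanishes on $P$. We apply Lemma \ref{lem-flat} to $E(g_i)$ and $K_i\cap\bar P$, and then Proposition \ref{prop-solve} to the metric $g_i$, the compact set $K_{i+1}$ and the sources $-\chi_kE(g_i)$. Taking $k$ large, we obtain a metric $g_{i+1}$ and a function $\chi$, equal to $1$ on an open neighborhood $O_i\subset K_{i+1}$ of $K_i\cap\bar P$, such that
\begin{equation}\label{eq-step}
E(g_{i+1})=(1-\chi)\,E(g_i)\quad\text{on }K_{i+1}.
\end{equation}
Since the corrections are supported in a compact set independent of $k$, we can also require that $g_{i+1}-g_i$ and its derivatives up to order $i$ be bounded by $2^{-i-1}\epsilon$.

The sequence $g_i$ converges smoothly to a metric $g$, equal to $g_0$ on $P$, for which $\tau$ is temporal. By \eqref{eq-step}, we have $E(g_l)=0$ on $O_i$ for all $l>i$. So $E(g)=0$ on $\bigcup O_i$, which is a neighborhood of $\bar P$. By Lemma \ref{lem-slow}, $g$ is vacuum near each point of $\bar P$.
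\end{proof}

\section{Extensions of globally hyperbolic spacetimes}\label{sec-gh}

Let $M$ be globally hyperbolic, let $\gamma$ be an exit in an extension $N$, and let $p=\gamma(1)$. We reverse the time orientation if necessary, so that $\gamma$ is future directed. The following lemma is a smooth variant of the description of the future boundary given in \cite{GLS}.

\begin{lem}\label{lem-chart}
There exist a connected open neighborhood $U$ of $p$ in $N$ which has a temporal function, and a past set $P$ of $U$, such that $P$ is a union of connected components of $U\cap M$ and contains $\gamma(s)$ for all $s<1$ close to $1$. The time orientations of $U$ and $M$ agree on $P$.
\end{lem}

\begin{proof}
Let $U_0$ be a convex normal neighborhood of $p$ with a temporal function which increases along $\gamma$. We denote by $[x,y]$ its geodesic segments, and recall that two points are joined by a causal curve in $U_0$ only if this segment is causal. We choose $o=\gamma(s_0)$, $s_0<1$, with $\gamma([s_0,1])\subset U_0$. Let $U$ be the chronological future of $o$ in $U_0$, and let
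$$P=\{x\in U:\ [o,x]\subset M\}.$$
This set is open and contains $\gamma(]s_0,1[)$. The two time orientations agree at $o$, hence on $P$.

Consider a continuous family $c_s$, $s\in[0,1]$, of future causal curves of $U_0$ which start at $o$ and end at points $x_s\in M$. We claim that if $c_0$ is contained in $M$, then so are all the $c_s$. The set of parameters $s$ for which $c_s\subset M$ is open. It is also closed, because the corresponding curves lie in the compact subset $\mJ_M^+(o)\cap\mJ_M^-(\{x_s: s\in[0,1]\})$ of $M$. This proves the claim.

Applying it to the segments $[o,x_s]$, where $x_s$ is a path in $U\cap M$, we see that $P$ is a union of components of $U\cap M$. Now let $x\in P$, and let $y\in U$ be in the causal past of $x$. We apply the claim to the broken geodesics $[o,y_s]\cup[y_s,x]$, where $y_s$ runs along the segment from $x$ to $y$, and obtain that $y\in P$.
\end{proof}

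Let $U'\subset U$ be a connected open neighborhood of $p$. We denote by $M\cup_PU'$ the manifold obtained from the disjoint union of $M$ and $U'$ by identifying the two copies of $P\cap U'$, and no other points. Since $P$ is closed in $U\cap M$, the graph of this identification is closed in $M\times U'$. The manifold $M\cup_PU'$ is therefore Hausdorff. It is connected, and contains the point $p\notin M$.

\begin{proof}[Proof of Theorem \ref{thm-gh}]
In view of Lemma \ref{lem-exit}, it is enough to prove the second statement. We apply Theorem \ref{thm-past} to the pair $(U,P)$ of Lemma \ref{lem-chart}. The new metric is vacuum on a connected neighborhood $U'$ of $p$, and it is equal to the metric of $M$ on $P$. Then $M\cup_PU'$ is a vacuum extension in which $\gamma$ is an exit.
\end{proof}

\section{An extendible spacetime which has no vacuum extension}\label{sec-ex}

We construct the example of Theorem \ref{thm-ex}. Two known results on Ricci flat Lorentzian $4$-manifolds will be used.

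The first is due to Ionescu and Klainerman \cite{IK}. Let $F$ be a function such that $F(q)=0$ and $dF_q\neq0$, and such that $\nabla^2F(X,X)<0$ for each nonzero null vector $X\in\ker dF_q$. Then each Killing field defined on $\{F<0\}$ near $q$ extends to a Killing field on a neighborhood of $q$.

The second is due to M\"uller zum Hagen \cite{MzH}. Near a point where a Killing field is timelike, the metric is real analytic in a suitable chart.

Let $(\varrho,\theta,z)$ be cylindrical coordinates on $\Rm^3$, and let $r^2=\varrho^2+z^2$. We choose a smooth and nowhere analytic function $\beta$ on $[-1,1]$, and a small $\epsilon>0$. Let $\psi$ be the Euclidean harmonic function on $\{r>1\}$ which tends to $0$ at infinity and is equal to $\epsilon\beta(z)$ on the unit sphere. It is axisymmetric and smooth up to the boundary. The one-form
$$
\varrho(\psi_\varrho^2-\psi_z^2)\,d\varrho+2\varrho\,\psi_\varrho\psi_z\,dz
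$$
is smooth and closed on $\{r\geq1\}$, vanishes on the axis, and is $O(r^{-3})$. It has a primitive $\kappa$ which tends to $0$ at infinity. This primitive is axisymmetric and vanishes on the axis, so $\kappa/\varrho^2$ is smooth. The Weyl metric
$$
g=-e^{2\psi}dt^2+e^{-2\psi}\big(e^{2\kappa}(d\varrho^2+dz^2)+\varrho^2d\theta^2\big)
$$
is then Ricci flat on $M=\Rm\times\{r>1\}$, see \cite[Chapter 20]{ES}. It is smooth on the axis and up to the boundary, so it extends to a static Lorentzian metric on $\Rm^4$. The function $t$ is temporal.

For the Minkowski metric, the function $F=1-r$ satisfies the convexity condition above at each point of $\{r=1\}$. We fix $\epsilon$ so small that this also holds for $g$.

\begin{lem}\label{lem-nolocal}
No point of $\{r=1\}$ has a neighborhood in $\Rm^4$ carrying a vacuum metric which is equal to $g$ on $\{r>1\}$.
\end{lem}

\begin{proof}
Suppose that $g^*$ is such a metric near $q$. By moving $q$ slightly, we can assume that it is not on the axis. The Killing fields $\partial_t$ and $\partial_\theta$ extend to Killing fields $X$ and $Y$ of $g^*$. Since $X$ is timelike, $g^*$ is analytic in some chart around $q$, and then so are its Killing fields. On $\{r>1\}$ we have
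$$
e^{2\psi}=-g(X,X),\qquad \varrho^2=-g(X,X)\,g(Y,Y),\qquad
dz=\pm\varrho^{-1}*(X^\flat\wedge Y^\flat\wedge d\varrho).
$$
These formulas extend $\psi$, $\varrho$ and $dz$ analytically to a neighborhood of $q$. By analytic continuation, the last form is closed, so that $z$ extends as well, and $d\psi\wedge d\varrho\wedge dz=0$. Since $d\varrho\wedge dz\neq0$ at $q$, we have $\psi=\Phi(\varrho,z)$ near $q$ for some analytic function $\Phi$. Then $\epsilon\beta(z)=\Phi(\sqrt{1-z^2},z)$ is analytic on an interval, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-ex}]
Suppose that $\iota:M\to N$ is the inclusion into a vacuum extension. We show that $\iota$ is smooth up to some boundary point; see \cite{Sb} for general results of this kind.

Let $\gamma$ be an exit. The quantities $e^{2\psi}\dot t$ and $g(\dot\gamma,\dot\gamma)$ are constant, and $\psi$ and $\kappa$ are bounded, so the Euclidean speed of $\gamma$ is bounded. Thus $\gamma$ also converges in $\Rm^4$, to a point $q\in\{r=1\}$, and extends there as a geodesic.

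We take coordinates at $q$ in which $M$ is a half space, and coordinates at $\gamma(1)$ in $N$. A parallel frame along $\gamma$ converges in both manifolds, hence $(\iota,\partial\iota)$ has a limit along $\gamma$. Being an isometry, $\iota$ satisfies
\begin{equation}\label{eq-iso}
\partial_\mu\partial_\sigma\iota^a=\Gamma^\lambda_{\mu\sigma}\,\partial_\lambda\iota^a-{}^N\Gamma^a_{bc}(\iota)\,\partial_\mu\iota^b\,\partial_\sigma\iota^c .
\end{equation}
Along the straight segments of the half space issued from $\gamma(s)$, this is an ordinary differential equation for $(\iota,\partial\iota)$. Its solution remains bounded, with $\iota$ in a compact part of the chart, for a length which does not depend on $s$ close to $1$. So $(\iota,\partial\iota)$ is bounded on a half ball centered at $q$. By differentiating \eqref{eq-iso}, we see that all the derivatives of $\iota$ are bounded there.

The map $\iota$ thus extends smoothly to a neighborhood of $q$, and its differential at $q$ is a linear isometry. The pull back of the metric of $N$ contradicts Lemma \ref{lem-nolocal}.
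\end{proof}

\section{Non-uniqueness beyond a maximal development}\label{sec-many}

We now prove Theorem \ref{thm-many}, by sending gravitational waves along the outer side of the horizon. We start from the vacuum extension constructed in Section \ref{sec-gh}. Changing notation, we denote by $U$ a convex normal neighborhood of $p$ on which the new metric $g$ is vacuum, by $\tau$ its temporal function, and by $P$ the part of the past set which lies in $U$. Futures and pasts are taken in $(U,g)$.

\begin{lem}\label{lem-gen}
The point $p$ is the future endpoint of a nontrivial null geodesic segment which is disjoint from $P$.
\end{lem}

\begin{proof}
Since $\mI^-(p)\subset P$ and $P$ is a past set, it is enough to find a point of $\mJ^-(p)\setminus P$ other than $p$. Assume that there is none, and let $B$ be a compact coordinate ball centered at $p$. The causal relation of $U$ is closed. So, for $q\in\mI^+(p)$ close to $p$, the closed set $\mJ^-(q)\setminus P$ does not meet $\partial B$. Each of its points is joined to $q$ by a segment inside it, hence it is contained in $B$, and it is compact.

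We consider the vacuum extension $M'=M\cup_P\mI^-(q)$, which is the disjoint union of $M$ and of the closed set $Z=\mI^-(q)\setminus P$. A future causal curve which meets $Z$ remains in $Z$. A causal curve contained in $Z$ has finite length, by compactness, and its past endpoint belongs to $Z$. Each inextensible causal curve of $M'$ therefore meets $M$ along a nonempty initial interval, which is inextensible in $M$. A Cauchy hypersurface of $M$ is then a Cauchy hypersurface of $M'$, against the maximality of $M$.
\end{proof}

We apply Lemma \ref{lem-slab} in $U$, to a compact neighborhood $K$ of $p$, with $t=\tau(p)-\eta/2$ and with the Cauchy data of $g$. To each small source $f$ supported in $K$, it associates a metric $g_f$ on the slab such that $E(g_f)=f$. From now on we work in this slab.

Let $p'\neq p$ be a point of the segment of Lemma \ref{lem-gen} which is close to $p$. Let $K'\subset K$ be a compact neighborhood of $p'$ on which $t<\tau<\tau(p)$. We say that a source is {\it admissible} if it is supported in $K'$ and vanishes on $P$. If $f$ is admissible and small, then $g_f=g$ on $P$ and $E(g_f)=0$ near $p$. By Lemma \ref{lem-slow}, $g_f$ is vacuum on a connected neighborhood $U_f$ of $p$. We obtain a vacuum extension
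$$M_f=M\cup_P(U_f,g_f),$$
in which $\gamma$ is an exit.

\begin{lem}\label{lem-wave}
For each neighborhood $W$ of $p$, there exists an admissible source $f$, with support disjoint from $\bar P$, such that $u=\frac{d}{ds}g_{sf}|_{s=0}$ is not of the form $\Lie_Xg$ on $W$.
\end{lem}

We postpone the proof, and first deduce the theorem.

\begin{proof}[Proof of Theorem \ref{thm-many}]
We fix a point $o\in P$ on $\gamma$, close to $p$, and let $v\in T_oM$ be the tangent vector to $\gamma$ such that $\exp_o v=p$. For small admissible $f$, we denote by $\tilde g_f$ the pull back of $g_f$ by its own exponential map at $o$. It is defined on a fixed neighborhood of $v$, and depends continuously on $f$ and smoothly on parameters. The geodesics with initial velocity close enough to $v$ remain in $P\cup U_f$, so they are geodesics of $M_f$. Consequently, an isometry between neighborhoods of $M\cup\{p\}$ in $M_f$ and $M_{f'}$ which is the identity on $M$ forces $\tilde g_f=\tilde g_{f'}$ near $v$. It is thus enough to produce $2^{\aleph_0}$ distinct germs $\tilde g_f$ at $v$.

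We choose inductively admissible sources $f_i$, with supports disjoint from $\bar P$, points $v_i\to v$, and numbers $\delta_i>0$. For a finite or infinite sequence $\sigma$ of zeros and ones, we write $f_\sigma=\sum\sigma_if_i$.

Assume that $f_1,\dots,f_{i-1}$ have been chosen. The causal future $Z_i$ of their supports is compact and does not contain $p$. Let $O_i$ be an open neighborhood of $v$, of diameter less than $1/i$ and made of timelike vectors, which $\exp_o$ maps diffeomorphically onto a set $W_i$ disjoint from $Z_i$. The corresponding geodesic segments avoid $Z_i$. Let $f$ and $u$ be given by Lemma \ref{lem-wave} for $W_i$.

Let $\sigma$ have length $i-1$. On the complement of $Z_i$, which is a past set of the slab, we have $g_{f_\sigma}=g$. The derivative of $g_{f_\sigma+sf}$ at $s=0$ solves there the same linear Cauchy problem as $u$, hence it is equal to $u$. On $O_i$ we thus have
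$$
\tilde g_{f_\sigma+sf}=\tilde g_0+s\,\exp_o^*(u+\Lie_Xg)+O(s^2),
$$
where the vector field $X$ on $W_i$ is the variation of the exponential map, and does not depend on $\sigma$. We choose a point $v_i\in O_i$ at which the first order term is not zero, and set $f_i=sf$ with $s>0$ small. There is then a number $\delta_i>0$ such that, for each $\sigma$ of length $i$,
$$
|\tilde g_{f_\sigma}(v_i)-\tilde g_0(v_i)|=0\ \text{ if }\sigma_i=0,\qquad
|\tilde g_{f_\sigma}(v_i)-\tilde g_0(v_i)|\geq3\delta_i\ \text{ if }\sigma_i=1 .
$$
We take $s$ so small that the addition of $f_i$ changes each of the finitely many values $\tilde g_{f_\sigma}(v_l)$, with $l<i$ and $\sigma$ of length $i-1$, by less than $2^{-i}\delta_l$. We also take it so small that all the series $f_\sigma$ converge smoothly, to sources for which $\tilde g_{f_\sigma}$ is defined.

For each infinite sequence $\sigma$, the source $f_\sigma$ is admissible. The distance from $\tilde g_{f_\sigma}(v_i)$ to $\tilde g_0(v_i)$ is at most $\delta_i$ if $\sigma_i=0$, and at least $2\delta_i$ if $\sigma_i=1$. Two sequences which differ at infinitely many places therefore give distinct germs at $v$. There are $2^{\aleph_0}$ sequences any two of which differ in this way.
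\end{proof}

\begin{proof}[Proof of Lemma \ref{lem-wave}]
We use the leading term of the classical high frequency expansion of gravitational waves, see \cite{CB}. Since $g$ is vacuum, the linearization of \eqref{eq-red} is
\begin{equation}\label{eq-lin}
-\tfrac12\Box_g\bar u+\mathcal R\,\bar u=T_g(w,f),\qquad \dv T_g(w,f)=0,
\end{equation}
with zero initial data. Here $\bar u=u-\frac12(\tr u)g$, and $\mathcal R$ is of order zero. We may allow complex sources, and take the real or the imaginary part at the end. We may also assume that $\tau>\max_{K'}\tau$ on $W$.

By perturbing the segment $[p',p]$, we find a null geodesic $c$ which passes through a point $q'\in\mI^+(p')$ interior to $K'$, and later through $W$. Note that $q'\notin\bar P$. The light cones issued from a timelike curve through an earlier point of $c$ are the levels of a function $\phi$, defined near the part of $c$ which runs from $q'$ to the top of the slab. Its gradient $L$ is nonzero, null and tangent to $c$, and satisfies $\nabla_LL=0$. We choose the sign of $\phi$ so that $L$ is future directed.

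The bundle $L^\perp/L$ is Euclidean of rank $n-2\geq2$. It thus carries a nonzero trace free symmetric form $A$ which is parallel along $L$. We identify this bundle with $\{L,\nu\}^\perp$, and view $A$ as a tensor which annihilates $L$ and $\nu$. We set $b=\chi A$, where $\chi\geq0$ is positive at $q'$ and has a small support contained in $K'\setminus\bar P$. Let $a$ be the solution of
$$2\nabla_La+(\Box_g\phi)\,a=b$$
which vanishes before the support of $b$. It is supported in a thin tube around $c$, it is trace free, and $a(L,\cdot)=0$. The form induced by $a$ on $L^\perp/L$ is a nonnegative multiple of $A$, and a positive multiple at the points of $c$ after $q'$. Hence $\langle a,a\rangle\geq0$, with strict inequality on $c\cap W$.

The null covector $d\phi$ is not characteristic for \eqref{eq-sound}. So there exists $w_0$, supported in the support of $b$, such that $T_g(w_0,0)(L,\cdot)=\frac12\dv b$. For large $\lambda$, we consider the source
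$$f_\lambda=-\tfrac12\, i\lambda\, e^{i\lambda\phi}\,b .$$
When $(\bar u,w)=e^{i\lambda\phi}(a,w_0)$ is inserted in \eqref{eq-lin}, the terms in $\lambda^2$ vanish because $L$ is null and $b(L,\cdot)=0$. The terms in $\lambda$ cancel by the choice of $a$ and $w_0$. The error is therefore bounded independently of $\lambda$. By the energy estimate, which controls $\bar u$ in $H^1$ and $w$ in $L^2$, the exact solution has the form
$$u_\lambda=e^{i\lambda\phi}a+r_\lambda,\qquad r_\lambda\text{ bounded in }H^1 .$$

Suppose that, for all $\lambda$, we have $u_\lambda=\Lie_{X_\lambda}g$ on a coordinate ball $B$ which is centered on $c$ and relatively compact in $W$. In coordinates, $\Lie_Xg$ is twice the symmetrized derivative of $X^\flat$, up to terms of order zero. By Korn's inequality, after subtracting Killing fields, we can thus assume that $X_\lambda$ is bounded in $H^1(B)$. Let $\zeta\geq0$ be compactly supported in $B$ and positive at its center. Since $a(L,\cdot)=0$, an integration by parts gives
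$$
\int\zeta\,\langle a,a\rangle+\int e^{-i\lambda\phi}\langle r_\lambda,\zeta a\rangle
=\int\langle u_\lambda,\zeta e^{-i\lambda\phi}a\rangle
=-2\int e^{-i\lambda\phi}\,\dv(\zeta a)\cdot X_\lambda .
$$
The families $r_\lambda$ and $X_\lambda$ are relatively compact in $L^2(B)$, and $e^{-i\lambda\phi}$ converges weakly to $0$. Both oscillatory integrals therefore tend to $0$, whereas $\int\zeta\langle a,a\rangle>0$. This contradiction proves the lemma.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BS1} P. Bernard and S. Suhr, {\it Lyapounov functions of closed cone fields: from Conley theory to time functions}, Comm. Math. Phys. {\bf 359} (2018), 467--498.

\bibitem{BS2} P. Bernard and S. Suhr, {\it Cauchy and uniform temporal functions of globally hyperbolic cone fields}, Proc. Amer. Math. Soc. {\bf 148} (2020), 4951--4966.

\bibitem{CB} Y. Choquet-Bruhat, {\it General relativity and the Einstein equations}, Oxford University Press, 2009.

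\bibitem{CBG} Y. Choquet-Bruhat and R. Geroch, {\it Global aspects of the Cauchy problem in general relativity}, Comm. Math. Phys. {\bf 14} (1969), 329--335.

\bibitem{Ch1}P. T. Chru\'sciel, {\it On uniqueness in the large of solutions of Einstein's equations (``strong cosmic censorship'')}, Proc. Centre Math. Appl. Austral. Nat. Univ. {\bf 27}, 1991.

\bibitem{Ch2} P. T. Chru\'sciel, {\it The existence theorem for the general relativistic Cauchy problem on the light-cone}, Forum Math. Sigma {\bf 2} (2014), e10.

\bibitem{CC} P. T. Chru\'sciel and W. Cong, {\it Gluing variations}, arXiv:2302.06928.

\bibitem{CG} P. T. Chru\'sciel and G. J. Galloway, {\it Horizons non-differentiable on a dense set}, Comm. Math. Phys. {\bf 193} (1998), 449--470.

\bibitem{CI} P. T. Chru\'sciel and J. Isenberg, {\it Nonisometric vacuum extensions of vacuum maximal globally hyperbolic spacetimes}, Phys. Rev. D {\bf 48} (1993), 1616--1628.

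\bibitem{Fr} S. Frittelli, {\it Note on the propagation of the constraints in standard $3+1$ general relativity}, Phys. Rev. D {\bf 55} (1997), 5992--5996.

\bibitem{GLS} G. J. Galloway, E. Ling and J. Sbierski, {\it Timelike completeness as an obstruction to $C^0$-extensions}, Comm. Math. Phys. {\bf 359} (2018), 937--949.

\bibitem{Ge} R. Geroch, {\it Singularities}, in Relativity (M. Carmeli, S. Fickler and L. Witten, eds.), Plenum, 1970, 259--291.

\bibitem{IK} A. D. Ionescu and S. Klainerman, {\it On the local extension of Killing vector-fields in Ricci flat manifolds}, J. Amer. Math. Soc. {\bf 26} (2013), 563--593.

\bibitem{KR} \'A. D. Kov\'acs and H. S. Reall, {\it Well-posed formulation of Lovelock and Horndeski theories}, Phys. Rev. D {\bf 101} (2020), 124003.

\bibitem{Ma} J. B. Manchak, {\it Global spacetime structure}, Cambridge University Press, 2020.

\bibitem{MzH} H. M\"uller zum Hagen, {\it On the analyticity of stationary vacuum solutions of Einstein's equation}, Proc. Cambridge Philos. Soc. {\bf 68} (1970), 199--201.

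\bibitem{ON} B. O'Neill, {\it Semi-Riemannian geometry}, Academic Press, 1983.

\bibitem{Re} A. D. Rendall, {\it Reduction of the characteristic initial value problem to the Cauchy problem and its applications to the Einstein equations}, Proc. Roy. Soc. London Ser. A {\bf 427} (1990), 221--239.

\bibitem{Ri} H. Ringstr\"om, {\it The Cauchy problem in general relativity}, European Mathematical Society, 2009.

\bibitem{Sb} J. Sbierski, {\it Uniqueness and non-uniqueness results for spacetime extensions}, Int. Math. Res. Not. (2024).

\bibitem{ES} H. Stephani, D. Kramer, M. MacCallum, C. Hoenselaers and E. Herlt, {\it Exact solutions of Einstein's field equations}, second edition, Cambridge University Press, 2003.

\bibitem{Ta} M. E. Taylor, {\it Partial differential equations III. Nonlinear equations}, second edition, Springer, 2011.

\end{thebibliography}

\end{document}
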